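# Tight Guarantees for Multi-pass Streaming Maximization of Submodular Functions with Applications

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how well a nondecreasing submodular function can be maximized under a cardinality constraint in $p$ passes over a stream. A threshold version of Greedy is known to achieve $1-(1+1/p)^{-p}-\varepsilon$ with little memory. This was known to be optimal for one pass. For two or more passes, to our knowledge, even the offline ratio $1-1/e$ had not been ruled out. We prove that $1-(1+1/p)^{-p}$ is *optimal for every $p$*: exceeding it by any constant requires $\Omega(n^{1/p})$ bits on streams of $n$ elements. The bound is unconditional, holds for randomized algorithms, and applies to explicitly given coverage functions. In particular, $5/9$ is optimal for two passes, and the ratio $1-1/e-\varepsilon$ takes $\Theta(1/\varepsilon)$ passes. We also obtain the exact thresholds for functions of bounded curvature and for partial set cover.

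## 1 Introduction

Data summarization, sensor placement and maximum coverage all ask for a small set of large value,

$$\max_{S\subseteq \mathcal V,\ |S|\le K}F(S),\tag{P}$$

where $F$ is nondecreasing and submodular, $F(\emptyset)=0$ and $|\mathcal V|=n$. Greedy solves (P) within a factor $1-1/e$ (Nemhauser et al., 1978), but it scans the ground set $K$ times. If only $p$ scans are affordable, one uses Alg. 1 instead. The parameter $\beta$ scales the size of the output, and $\beta=1$ corresponds to (P).

> **Algorithm 1: Threshold Greedy**
> **Input:** number of passes $p$, integers $K$ and $\beta K$, an estimate $V\le \mathrm{OPT}$
> 1. $S\leftarrow\emptyset$.
> 2. In pass $j=1,\dots,p$, add the arriving element $e$ to $S$ if $|S|<\beta K$ and $F(S\cup\{e\})-F(S)\ge \tau_j:=\frac VK(1+\beta/p)^{-j}$.
>
> **Output:** $S$

For $\beta=1$ and $V=\mathrm{OPT}$, its ratio is $1-(1+1/p)^{-p}$ (Badanidiyuru et al., 2014, for $p=1$; Norouzi-Fard et al., 2018). Liu and Vondrák (2019) showed that no other choice of $p$ thresholds does better.

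Much less is known about arbitrary algorithms. Feldman et al. (2020) proved that $1/2$ is optimal in one pass. For $p\ge2$, the best hardness we know of is $1-1/e$ (McGregor and Vu, 2017). This leaves open whether two passes already suffice to match Greedy.

We close the gap for every $p$. Our construction has a parallel in Bian et al. (2017). They describe Greedy by a triangular linear program (LP), and then realize its extremal solution by a function on which each greedy choice *ties* with an optimal element. We realize the corresponding LP for passes, with ties so complete that no small-memory algorithm can resolve them in time. Our main contributions are:

- We prove that no $p$-pass algorithm with $o(n^{1/p})$ bits exceeds $1-(1+1/p)^{-p}$ by a constant, even if it only estimates the optimal value.
- For curvature $\alpha$ and large $K$, we show that the threshold is $1-\alpha(1+1/p)^{-p}$.
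- For covering all but a fraction $\delta$ of a universe, we show that the threshold is $p(\delta^{-1/p}-1)$.

**Notation.** We write $[m]=\{1,\dots,m\}$ and $F(e\mid S)=F(S\cup\{e\})-F(S)$. OPT is the value of (P). We put
$$\lambda_p(\beta)=(1+\beta/p)^{-p},\qquad \lambda_p=\lambda_p(1).$$
Logarithms are binary.

## 2 Streaming Algorithms and Curvature

We prove the lower bound in a model that restricts only memory.

**Definition 1 (Streaming algorithm).** A *$p$-pass algorithm with $s$ bits* reads a stream of known length $p$ times, always in the same order. Between two items it is in one of $2^s$ states. Its next state is an arbitrary function of the current state, the item, the position, the pass and a random string. The random string is not charged to the memory, and the initial state and the output may also depend on it.

In a *set stream*, the items are subsets of a universe $[u]$, and $F$ is the size of the union.

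**Remark 1.** In the usual oracle model, an algorithm stores $s$ elements and $s$ words of $O(\log n)$ bits, and evaluates $F$ on sets of stored elements. On a set stream with $u=O(\log n)$, it is an algorithm with $O(s\log n)$ bits in the sense of Definition 1.

**Definition 2 (Curvature; Conforti and Cornuéjols, 1984).** A submodular $F$ has *curvature at most $\alpha$* if $F(e\mid S)\ge(1-\alpha)F(\{e\})$ whenever $e\notin S$.

## 3 The Approximation Threshold

Theorem 1 is our main result, and Section 3.3 shows that Alg. 1 matches it. Omitted proofs are in the appendix. Call a set stream *complete* if $K$ of its sets partition the universe.

**Theorem 1.** *Fix an integer $p\ge1$ and reals $\beta,\varepsilon>0$. There are arbitrarily large $K$, and for each of them constants $c,C>0$, such that the following holds for all large $n$. Consider streams of $n$ subsets of $[u]$, where $u=\lceil C\log n\rceil$ and each set has at most $(1+\varepsilon)u/K$ points. Put*
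$$u^*=(1-\lambda_p(\beta)+\varepsilon)\,u.$$
*A $p$-pass algorithm needs at least $c\,n^{1/p}$ bits to perform either of the following tasks with probability $2/3$:*

*a) given a complete stream, output the positions of at most $\beta K$ sets that cover more than $u^*$ points;*

*b) distinguish complete streams from streams in which every family of at most $\beta K$ sets covers at most $u^*$ points.*

### 3.1 Interpreting Theorem 1

For $\beta=1$ and $p=1,2,3,4$, the thresholds are $1/2$, $5/9$, $37/64$ and $369/625$. They increase to $1-1/e$ without reaching it. The universe has logarithmic size, so the theorem applies to every algorithm with memory polynomial in $K$, $u$ and $\log n$.

To see where the constant comes from, let $\mathrm{OPT}=1$. The LP of Bian et al., with curvature and submodularity ratio equal to one, constrains the gain $x_j$ of the $j$-th greedy step by $\sum_{i<j}x_i+Kx_j\ge1$. Now let $x_j$ be the gain of a *pass* that selects $K/p$ elements. By the time an optimal element is examined, it may have lost value to the selections of the same pass. The sum therefore acquires a diagonal term:

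$$\sum_{i\le j}x_i+p\,x_j\ge1,\qquad j\in[p].\tag{1}$$

All rows are tight at $x_j=\frac1p(1+1/p)^{-j}$, and these gains add up to $1-\lambda_p$.

The tight solution divides the uncovered mass by $1+1/p$ in each pass. If $X$ is a standard exponential variable, then $\mathbb E\,e^{-X/p}=1/(1+1/p)$. This suggests exposing each point of the universe, in each pass, to a stretch of the stream whose length is exponentially distributed. We implement this with random intervals, on a finer scale for each successive pass.

### 3.2 Proof of Theorem 1

**Proof overview.** The sets correspond to the leaves of a tree of height $p$. Pointers single out $K$ special leaves, which partition the universe. All leaves tie in expected size (Lemma 1), but the other leaves overlap as badly as (1) allows (Lemma 2). Each pointer arrives after the subtrees it chooses between, so a pass resolves only one level of the tree. After $p$ passes the algorithm cannot tell whether the special sets were present (Lemma 3).

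**The proof.** Let $b\ge2$ and $N\ge2$ be integers, to be chosen later, and put

$$m=b^2,\qquad W=m+b-1,\qquad K=W^p,\qquad \theta=1/b,\qquad q=1-\theta .$$

*The tree.* A *pointer stream* of height $0$ is a single bit. A pointer stream of height $d\ge1$ is a sequence of $W$ blocks. Block $x$ consists of $N$ pointer streams of height $d-1$, *followed by* a pointer $i_x\in[N]$.

We view a pointer stream of height $p$ as a tree. Each leaf carries a bit. Each internal node has children $(x,i)\in[W]\times[N]$, and we call its children $(x,i_x)$ *marked*. A node is *special* if every step on the path to it from the root goes to a marked child. There are $K$ special leaves. The other leaves are *decoys*.

*A random point.* Fix a pointer stream. Independently at each internal node, draw an integer $a\le m$ with

$$\Pr[a]=\begin{cases}1/W,&2\le a\le m,\\ q^{1-a}/W,&a\le1.\end{cases}$$

These probabilities sum to $(m-1+b)/W=1$. At the same node, draw independent coins $c_{x,i}\in\{0,1\}$ with

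$$\Pr[c_{x,i}=1]=h_x:=\frac1{\min\{b,\ W-x+1\}}.$$

Thus $h_x=\theta$ for $x\le m$, and $h_W=1$. Let $y$ be the least $x\ge\max\{1,a\}$ with $c_{x,i_x}=1$. Whatever the pointers are,

$$\Pr[a,y]=\frac{\theta\,q^{\,y-a}}{W}\qquad\text{for } y\in[m],\ a\le y.\tag{2}$$

The point *reaches* the root. If it reaches a node, it also reaches every child $(x,i)$ for which $a\le x\le y$ and $c_{x,i}=1$, where $a$, $y$ and the coins are those of that node.

**Lemma 1.** *Given that the point reaches an internal node, it reaches any fixed child with probability $1/W$. It reaches exactly one marked child, the one in block $y$.*

*Proof.* Let $\pi_x=\Pr[a\le x\le y]$. Then $\pi_1=b/W$ and $\pi_{x+1}=(1-h_x)\pi_x+\Pr[a=x+1]$. Induction gives $\pi_x=1/(h_xW)$. The event $a\le x\le y$ does not depend on the coins of block $x$, so each child in that block is reached with probability $h_x\pi_x=1/W$. The second claim follows from the definition of $y$. ∎

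So the point reaches each leaf with probability $1/K$, and it reaches exactly one special leaf. The next lemma is the core of the argument.

**Lemma 2.** *Let $\mathcal S$ be a family of at most $\beta K$ decoys, and let $\beta'=\beta(W/m)^p$. The point reaches no leaf of $\mathcal S$ with probability at least*
$$q^{\beta'}\,(m/W)^p\,\lambda_p(\beta').$$

*Proof.* Let $v_1,\dots,v_p$ be the special internal nodes that the point reaches, starting with the root. Let $(a_j,y_j)$ be the pair drawn at $v_j$. These pairs are independent and identically distributed.

Say that a decoy has *level* $j$ if step $j$ is the first step on its path that goes to an unmarked child. Let $x_1,\dots,x_j$ be the blocks of its first $j$ steps. Call the decoy *exposed* if

$$y_1=x_1,\ \dots,\ y_{j-1}=x_{j-1},\qquad a_j\le x_j\le y_j .$$

Only exposed decoys can be reached. Give a decoy of level $j$ the weight $W^{-(p-j)}$, and let $L$ be the total weight of the exposed members of $\mathcal S$.

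Condition on all pairs $(a_j,y_j)$, and suppose that every $y_j\le m$. Consider an unmarked child of $v_j$ in a block between $a_j$ and $y_j$, and let $z$ be the weight of $\mathcal S$ in its subtree. The child is reached with probability $\theta$. Given this, a member of $\mathcal S$ in its subtree is reached with probability at most $\min\{1,z\}$, by Lemma 1 and the union bound. Different unmarked children use independent randomness, which the conditioning does not affect. Since $1-\theta\min\{1,z\}\ge q^z$,

$$\Pr[\text{no leaf of }\mathcal S\text{ is reached}]\ \ge\ \mathbb E\big[q^L\,\mathbf 1\{y_1,\dots,y_p\le m\}\big].\tag{3}$$

We now change the measure. Put $\nu=\beta'/p$ and $r=q^{1+\nu}$. Under $Q$, the pairs are independent, $y_j$ is uniform on $[m]$, and $g_j=y_j-a_j$ is independent of $y_j$, with
$$Q[g_j=g]=(1-r)r^g\qquad(g\ge0).$$
Informally, $Q$ describes a point left uncovered by the tight LP solution. By (2), the likelihood ratio of one pair is

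$$\frac{\Pr[a_j,y_j]}{Q[a_j,y_j]}=\kappa\,q^{-\nu g_j},\qquad \kappa=\frac{\theta m}{(1-r)W}\ \ge\ \frac{m}{(1+\nu)W}.$$

The last step is Bernoulli's inequality $1-r\le(1+\nu)\theta$. By Jensen's inequality, the right side of (3) is

$$\kappa^p\,\mathbb E_Q\big[q^{L-\nu\sum_jg_j}\big]\ \ge\ \kappa^p\,q^{\,\mathbb E_QL-\beta' r/(1-r)}.\tag{4}$$

For every $x\in[W]$ we have $Q[y_j=x]\le1/m$ and

$$Q[a_j\le x\le y_j]=\frac1m\sum_{y=x}^m r^{y-x}\le\frac1{m(1-r)}.$$

Hence a decoy of level $j$ contributes at most
$$\frac{W^{-(p-j)}m^{-j}}{1-r}\le \frac{m^{-p}}{1-r}$$
to $\mathbb E_QL$. This bound is the same for all levels and positions, which is the tie we need. It gives $\mathbb E_QL\le\beta'/(1-r)$. The exponent of $q$ in (4) is therefore at most $\beta'$, and the lemma follows. ∎

As $b\to\infty$, the bound of Lemma 2 tends to $\lambda_p(\beta)$. Fix any $b$ large enough that it is at least $\lambda_p(\beta)-\varepsilon/2$. This fixes $W$ and $K$.

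*Hiding the special leaves.* For $\sigma\in\{0,1\}$, define distributions $\mathcal D_d^\sigma$ on pointer streams of height $d$, and let $\mathcal D_d=\frac12(\mathcal D_d^0+\mathcal D_d^1)$. The stream $\mathcal D_0^\sigma$ is the bit $\sigma$. In $\mathcal D_d^\sigma$, the pointers are independent and uniform. Given the pointers, the marked children are drawn from $\mathcal D^\sigma_{d-1}$ and the others from $\mathcal D_{d-1}$, all independently. Under $\mathcal D_p^\sigma$, every special leaf carries the bit $\sigma$.

The *advantage* of an algorithm is its acceptance probability under $\mathcal D_p^1$ minus that under $\mathcal D_p^0$.

**Lemma 3.** *Every $p$-pass algorithm with $s$ bits has advantage at most $2pK\sqrt{2^ps/N}$.*

*The reduction.* Put $R=\lceil4\beta K\rceil$ and $N=\lfloor(n/R)^{1/p}/W\rfloor$. We turn a pointer stream into a set stream. The random string supplies the draws $a$ and $c_{x,i}$ of $u$ independent points. It also supplies an independent uniform *slot* in $[R]$ for every leaf.

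On reading a leaf, we emit $R$ sets. If its bit is $1$, the set in its slot consists of the points that reach the leaf. All other emitted sets are empty. We pad the stream to length $n$ with empty sets.

The condition $x\le y$ at a node depends only on the pointers $i_1,\dots,i_{x-1}$ of that node, and these precede block $x$. So we can compute each set when it is due, by remembering at most $pW$ pointers of the current ancestors. In pass $j$ we also record the pointers of the special nodes at depth $j-1$, so that after pass $p$ we know which leaves are special. Together this takes at most $2pK\lceil\log N\rceil$ bits.

Fix the pointer stream. Call the $u$ points *typical* if

- each leaf is reached by at most $(1+\varepsilon)u/K$ of them, and
- each family of at most $\beta K$ decoys is reached by at most $u^*$ of them.

By Lemmas 1 and 2 and Hoeffding's inequality, the points are atypical with probability at most

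$$n\,e^{-2\varepsilon^2u/K^2}+(n+1)^{\beta K}e^{-\varepsilon^2u/2}.$$

This is below $1/24$ when $C$ is large enough. Under $\mathcal D_p^1$ the set stream is complete, by Lemma 1. Under $\mathcal D_p^0$ every nonempty set comes from a decoy.

Given an algorithm for task b), accept when it answers "complete". The advantage is at least $(\frac23-\frac1{24})-(\frac13+\frac1{24})=\frac14$.

Given an algorithm for task a), accept when one of the first $\lfloor\beta K\rfloor$ positions it outputs is the slot of a special leaf. Under $\mathcal D_p^1$, a correct output on typical points must contain such a position. So we accept with probability at least $\frac23-\frac1{24}$. Under $\mathcal D_p^0$, the set stream does not depend on the slots of the special leaves. So we accept with probability at most $\beta K/R\le\frac14$. The advantage is again at least $\frac14$.

If the given algorithm has $s$ bits, Lemma 3 yields in both cases

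$$s\ \ge\ \frac{N}{2^{p+6}p^2K^2}-2pK\lceil\log N\rceil=\Omega(n^{1/p}).$$

This proves Theorem 1. ∎

### 3.3 Tightness Result

The ratio in Theorem 1 cannot be lowered. The following guarantee is known for $\beta=1$, and we include the short argument for general $\beta$.

**Lemma 4.** *Alg. 1 returns a set with $F(S)\ge(1-\lambda_p(\beta))V$.*

*Proof.* Let $\phi$ be the piecewise linear function on $[0,\beta]$ with $\phi(j\beta/p)=V\big(1-(1+\beta/p)^{-j}\big)$ for $j=0,\dots,p$. Its $j$-th piece has slope $K\tau_j$, so it is concave.

If pass $j$ ends with $|S|<\beta K$, then all marginal gains are at most $\tau_j$. Submodularity gives $F(S)\ge V-K\tau_j=\phi(j\beta/p)$. This proves the lemma if $S$ never fills up.

It remains to show that $F(S)\ge\phi(|S|/K)$ at all times. Before an insertion in pass $j$, induction and the previous paragraph give $F(S)\ge\phi(t)$ for $t=\max\{|S|/K,\,(j-1)\beta/p\}$. The insertion gains at least $\tau_j$, and the slope of $\phi$ beyond $t$ is at most $K\tau_j$. So the inequality is preserved. ∎

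For $\beta=1$, the estimate $V$ can be replaced by $O(\varepsilon^{-1}\log (2K))$ parallel guesses, at the loss of a factor $1-\varepsilon$ (Badanidiyuru et al., 2014).

## 4 Applications

### 4.1 The Number of Passes Needed to Approach Greedy

**Proposition 1.** *Consider algorithms for (P) that store $\mathrm{poly}(K,\log n)$ elements and words. None achieves $1-1/e$ in a constant number of passes. As $\varepsilon\to0$, the least number of passes that achieves $1-1/e-\varepsilon$ is $(1+o(1))/(2e\varepsilon)$.*

*Proof.* We have $\lambda_p>1/e$ and $\lambda_p=1/e+1/(2ep)+O(p^{-2})$. Apply Theorem 1, Remark 1 and Lemma 4. ∎

The lower bound carries over to matroid and knapsack constraints, which contain (P) as a special case.

### 4.2 Functions of Bounded Curvature

Offline, the optimal ratio for curvature $\alpha$ is $1-\alpha/e$ (Sviridenko et al., 2015). With $p$ passes, $\lambda_p$ takes the place of $1/e$.

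**Proposition 2.** *Fix $p\ge1$, $\alpha\in(0,1]$ and $\varepsilon\in(0,1/e)$, and consider functions of curvature at most $\alpha$.*

*a) For arbitrarily large constants $K$, achieving the ratio $1-\alpha\lambda_p+2\varepsilon$ with probability $2/3$ in $p$ passes requires storing $\Omega(n^{1/p}/\log n)$ elements and words.*

*b) A deterministic $p$-pass algorithm achieves $1-\alpha\lambda_p-O(\varepsilon+K^{-1/3})$ and stores $(K/\varepsilon)^{O(pK)}$ elements.*

The memory in b) is independent of $n$, so the two parts locate the threshold for large $K$. The algorithm is not efficient in $K$.

### 4.3 Partial Set Cover

Here the task is to cover all but a fraction $\delta$ of the universe. The number of sets used is compared with the size $K^*$ of a smallest full cover. For constant $\delta$, Chakrabarti and Wirth (2016) determined the best $p$-pass ratio to be $\delta^{-1/p}$ up to factors depending on $p$. We obtain its exact value.

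**Proposition 3.** *Fix $\delta\in(0,1)$ and let $\beta^*=p(\delta^{-1/p}-1)$.*

*a) With $p$ passes and $\mathrm{poly}(u)\log n$ bits, one can find a partial cover of at most $\lceil\beta^*K^*\rceil$ sets.*

*b) For any fixed $\beta<\beta^*$, finding one of at most $\beta K^*$ sets in $p$ passes requires $\Omega(n^{1/p})$ bits, already for $u=O(\log n)$.*

*Proof.* Note that $\lambda_p(\beta^*)=\delta$. For a), run Alg. 1 for every $K\le u$, with $V=u$ and output size $\lceil\beta^*K\rceil$. Return the smallest partial cover found. By Lemma 4, the run with $K=K^*$ succeeds. For b), apply Theorem 1a) with $\varepsilon<\lambda_p(\beta)-\delta$, noting that $K^*\le K$ on complete streams. ∎

## 5 Related Work

**Relation to Bian et al. (2017).** Building on Conforti and Cornuéjols (1984), they bound Greedy through a triangular LP and attain the bound with a function whose marginal gains tie. Our argument resembles theirs, with three differences.

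1. Our LP (1) has an extra diagonal term, which turns $(1-1/K)^K$ into $(1+1/p)^{-p}$.
2. Their instance needs to defeat one run of one algorithm. Ours must defeat every family of decoys, and the change of measure in Lemma 2 certifies this.
3. They may break ties adversarially. We must prove that the algorithm lacks the information to break them.

**One-pass lower bounds.** Norouzi-Fard et al. (2018) proved the bound $1/2$ for a restricted oracle, and Feldman et al. (2020) proved it in general. We take two ideas from the latter work. One is to hide each optimal element among decoys that only later parts of the stream expose. The other is to let all hidden positions carry a common bit. The stationary intervals (2) are what allow us to iterate: they make all leaves tie, so the levels can be nested with vanishing loss.

**Multi-pass lower bounds.** Hiding a relevant subinstance among many irrelevant ones is a standard device (Alon et al., 2015). Assadi and Khanna (2018) use it for distributed maximum coverage, and Chakrabarti and Wirth (2016) use pointer trees for set cover. Lemma 3 is a pass-elimination argument in the manner of Guha and McGregor (2008). We claim no novelty for that technique. The new part is the set system and its exact analysis.

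**Curvature and submodularity ratio.** Proposition 2b) uses the decomposition of Sviridenko et al. (2015). Streaming algorithms that branch on guessed marginal gains, with memory exponential in $K$, appear in Huang et al. (2022). For non-submodular functions, Elenberg et al. (2017) showed that a bounded submodularity ratio does not suffice for a constant guarantee in one adversarially ordered pass.

## 6 Conclusion

We showed that Threshold Greedy has the optimal ratio among small-memory algorithms for every fixed number of passes. We also found the thresholds for bounded curvature and for partial cover.

Three questions remain. Our instances have $K$ exponential in $p$, and better ratios may be possible for smaller $K$. We have not determined the best ratio with memory between $n^{1/p}$ and $n$. Finally, we do not know whether Proposition 2b) holds with memory polynomial in $K$.

# Appendix

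## A Proof of Lemma 3

Let $\mathrm{adv}_d(s)$ be the largest advantage of a $d$-pass algorithm with $s$ bits in telling $\mathcal D_d^1$ from $\mathcal D_d^0$. An algorithm with no passes sees nothing, so $\mathrm{adv}_0=0$. We prove

$$\mathrm{adv}_d(s)\le W\Big(\mathrm{adv}_{d-1}(2s)+2\sqrt{s/N}\Big).\tag{5}$$

Unrolling (5) gives
$$\mathrm{adv}_p(s)\le\sum_{j=1}^p2W^j\sqrt{2^{j-1}s/N}\le2pK\sqrt{2^ps/N}.$$

The supports of $\mathcal D^0_{d-1}$ and $\mathcal D^1_{d-1}$ are disjoint. Write $\sigma(Z)$ for the bit that the special leaves of a stream $Z$ carry. Let $\mathcal A$ be a $d$-pass algorithm with $s$ bits and advantage $\eta$.

**Step 1: isolate one block.** For $x=0,\dots,W$, define $H_x$ like $\mathcal D_d^0$, except that the marked children of blocks $1,\dots,x$ are drawn from $\mathcal D^1_{d-1}$. For some $x$, the acceptance probability under $H_x$ exceeds that under $H_{x-1}$ by at least $\eta/W$.

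The blocks other than $x$ have the same law in both distributions and are independent of block $x$. By averaging, we can fix them, and the random string of $\mathcal A$, so that the difference is still at least $\eta/W$.

In the equal mixture of the two distributions, block $x$ consists of independent $Z_1,\dots,Z_N\sim\mathcal D_{d-1}$ and an independent uniform pointer $i$. On this mixture, $\mathcal A$ outputs $\sigma(Z_i)$ with probability at least $\frac12+\frac{\eta}{2W}$.

**Step 2: the first pass retains little about $Z_i$.** Let $M'$ and $M$ be the states of $\mathcal A$ in its first pass just after $Z_i$ and just after $Z_N$, respectively. The pointer comes later, so $M$ is a function of $Z_1,\dots,Z_N$ alone. Let $T=(i,Z_{<i},M)$. Since $Z_i$ is independent of $(i,Z_{<i})$, the chain rule for mutual information gives

$$I(Z_i;T)=\frac1N\sum_{l=1}^NI(Z_l;M\mid Z_{<l})\le\frac sN .$$

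By Pinsker's inequality, the law of $(T,Z_i)$ is within total variation distance $\sqrt{s/N}$ of the product of its marginals.

Given $(T,Z_i)$, the suffix $Z_{>i}$ consists of independent samples from $\mathcal D_{d-1}$, conditioned on taking $\mathcal A$ from $M'$ to $M$. This conditional law depends only on $(i,M',M)$.

**Step 3: remove the first pass.** We build a $(d-1)$-pass algorithm $\mathcal B$ for an input $Z\sim\mathcal D_{d-1}$. Its random string contains a sample of $T$. For each state $\mu$, it also contains a suffix $Z_{>i}(\mu)$ drawn from the conditional law for $(i,\mu,M)$. If that law is undefined, the suffix is arbitrary.

Without reading its input, $\mathcal B$ completes the first pass of $\mathcal A$ from the state $M$, using $i$ and the fixed later blocks. If $d=1$, this already gives the output.

Otherwise, pass $t$ of $\mathcal B$ simulates pass $t+1$ of $\mathcal A$, with $Z$ in place of $Z_i$. During its own first pass, $\mathcal B$ also replays the first pass of $\mathcal A$ on $Z$. This gives it $M'$ by the time the suffix is first needed. It keeps $M'$ and uses $Z_{>i}(M')$ as the suffix in every pass. So $\mathcal B$ needs $2s$ bits.

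If $(T,Z)$ had the law of $(T,Z_i)$, the simulation would be exact. In fact $T$ and $Z$ are independent, so by Step 2, $\mathcal B$ outputs $\sigma(Z)$ with probability at least $\frac12+\frac\eta{2W}-\sqrt{s/N}$. Its advantage is therefore at least $\eta/W-2\sqrt{s/N}$, which proves (5). ∎

## B Proof of Proposition 2

**Part a).** On the streams of Theorem 1 with $\beta=1$, define

$$F(S)=\alpha\,\frac{|\bigcup S|}{u}+(1-\alpha)(1+\varepsilon)\frac{|S|}K .$$

Every singleton has value at most $(1+\varepsilon)/K$, and every marginal gain is at least $(1-\alpha)(1+\varepsilon)/K$. So the curvature is at most $\alpha$.

On a complete stream, $\mathrm{OPT}=\alpha+(1-\alpha)(1+\varepsilon)\le1+\varepsilon$. A solution that covers at most $u^*$ points falls short of OPT by at least $\alpha(\lambda_p-\varepsilon)$. Its ratio is then at most
$$1-\frac{\alpha(\lambda_p-\varepsilon)}{1+\varepsilon}<1-\alpha\lambda_p+2\varepsilon.$$
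An algorithm with the stated ratio thus performs task a) of Theorem 1, and Remark 1 applies.

**Part b).** We may assume $n\ge K\ge8$ and $\mathrm{OPT}>0$. Let $\ell$ be the modular function with $\ell(e)=(1-\alpha)F(\{e\})$, and let $G=F-\ell$. Then $G$ is nondecreasing and submodular. Subadditivity of $F$ gives $G\le\alpha F$.

*The algorithm.* Suppose first that we know $V\in[\mathrm{OPT},2\,\mathrm{OPT})$, and put $\xi=\varepsilon V/K$. The *type* of an element $e$ at a set $S$ is
$$\big(\lfloor G(e\mid S)/\xi\rfloor,\ \lfloor\ell(e)/\xi\rfloor\big).$$
There are at most $(K/\varepsilon+1)^2$ types.

We maintain a tree of sets with root $\emptyset$. When an element $e$ with $F(\{e\})\ge\xi$ arrives, in any pass, we inspect each existing node $S$ with $e\notin S$ and $|S|<pK$. If $S$ has no child of the type of $e$ at $S$, we create the child $S\cup\{e\}$ with that type. Separately, we keep $K$ elements of largest $\ell$. At the end we return the best set of at most $K$ stored elements.

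To dispense with $V$, run one tree for each power of two. Let $\Delta$ be the largest singleton value seen so far. Trees with $V<\Delta$ are discarded, and trees with $V>K\Delta/\varepsilon$ are still trivial. So only $O(\log(K/\varepsilon))$ trees are stored at any time.

*A random path in the tree.* Let $t=\lceil K^{2/3}\rceil$. Remove from an optimal solution the elements of value below $\xi$, and let $O$ be the best subset of the rest with $|O|\le K-t$. By submodularity,
$$F(O)\ge(1-t/K-2\varepsilon)\,\mathrm{OPT}.$$

For the analysis only, *activate* each of the $p|O|$ arrivals of elements of $O$ independently with probability $1/p$. Start at $S=\emptyset$. At an active arrival of $o\notin S$, move to the child of $S$ that has the type of $o$. This child exists once the arrival has been processed. Let $S_j$ be the set reached after pass $j$, with $S_0=\emptyset$.

*The submodular part.* The function $\hat G=\min\{G,G(O)\}$ is nondecreasing and submodular. An active arrival of $o$ in pass $j$ raises $\hat G$ by at least $\hat G(o\mid S)-\xi$. The activation is independent of the current $S$, and $\hat G(o\mid S)\ge\hat G(o\mid S_j)$. Summing over $o\in O$,

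$$\mathbb E\big[\hat G(S_j)-\hat G(S_{j-1})\big]\ \ge\ \frac1p\Big(G(O)-\mathbb E\,\hat G(S_j)-K\xi\Big).$$

These are the rows of (1). They say that $D_j=G(O)-\mathbb E\,\hat G(S_j)-K\xi$ satisfies $(1+1/p)D_j\le D_{j-1}$. Hence

$$\mathbb E\big[G(O)-\hat G(S_p)\big]\le\lambda_pG(O)+K\xi\le\alpha\lambda_pF(O)+K\xi.\tag{6}$$

*The modular part.* Sort $O$ by increasing $\ell$, and let $X_l$ count the active arrivals of its first $l$ elements. Then $X_l-l$ is a sum of $l$ independent variables of mean zero and variance at most one. By Kolmogorov's inequality, the event

$$\mathcal E=\{X_l\le l+t\ \text{ for all } l\le|O|\}$$

has probability at least $1-K/t^2\ge1-K^{-1/3}$. On $\mathcal E$ we have $|S_p|\le K$. Complete $S_p$ to a set $S^+$ of size $K$ by adding unused elements of largest $\ell$. These can be taken from the stored list.

Fix $\tau>0$, and suppose that exactly $l$ elements of $O$ have $\ell(o)<\tau$. We claim that $S^+$ has at least $|O|-l$ elements with $\ell(e)+\xi\ge\tau$.

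- If some added element has $\ell(e)<\tau$, then $S^+$ contains every element with $\ell(e)\ge\tau$, and the claim holds.
- Otherwise, every member of $S^+$ with $\ell(e)+\xi<\tau$ was chosen at an active arrival of one of those $l$ elements. There are at most $l+t$ such members, and $K-l-t\ge|O|-l$.

Integrating the claim over $\tau$ gives $\ell(S^+)\ge\ell(O)-K\xi$.

*Conclusion.* The random variable in (6) is nonnegative, so conditioning on $\mathcal E$ increases its mean by a factor of at most $1/(1-K^{-1/3})$. Some outcome in $\mathcal E$ therefore satisfies

$$F(S^+)\ \ge\ \hat G(S_p)+\ell(O)-K\xi\ \ge\ F(O)-\frac{\alpha\lambda_pF(O)+K\xi}{1-K^{-1/3}}-K\xi .$$

Since $K\xi\le2\varepsilon\,\mathrm{OPT}$, this is at least $\big(1-\alpha\lambda_p-O(\varepsilon+K^{-1/3})\big)\mathrm{OPT}$. All elements of $S^+$ are stored, so the output is at least as good. ∎
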